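\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
\newcommand{\curl}{\mathop{\mathrm{curl}}}
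\newcommand{\dd}{\,{\rm d}}
\newcommand{\tmu}{{\tilde\mu}}
\newcommand{\QED}{\mbox{}\hfill$\Box$}

\begin{document}

\title{On the inviscid instability of the Batchelor vortex\\ at every swirl number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Batchelor trailing vortex is an unstable solution of the
three-dimensional Euler equations for every nonzero value of the swirl number
$q$. Instability had been established for $q<1.25$, and formal and numerical
studies indicated that the vortex is stable for $q>2.31$. More generally, the
Lamb-Oseen vortex is destabilized by any localized analytic axial flow, however
weak, whose profile has nonzero curvature on the axis. We construct infinitely
many unstable long waves in a single Fourier sector, we compute their growth
rates asymptotically, and we deduce nonlinear instability in the energy norm.
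\end{abstract}

\section{Introduction}\label{sec1}

A jet or a wake in an ideal fluid is generally expected to become stable when it
rotates fast enough about its axis. The standard test case for this principle is
the {\em Batchelor vortex} \cite{Ba}, a model for the trailing vortices behind a
wing, in which both the axial vorticity and the axial velocity are Gaussian. It
depends on a single parameter, the {\em swirl number} $q$, which measures the
strength of the rotation relative to the axial flow. The problem of finding the
values of $q$ for which this flow is stable has been studied for fifty years,
partly because of its connection with vortex breakdown.

The computations of Lessen, Singh, and Paillet \cite{LSP}, later refined by Mayer
and Powell \cite{MP}, show strong inviscid instabilities which disappear when $q$
exceeds approximately $1.5$. Leibovich and Stewartson \cite{LS} explained them
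by an asymptotic analysis of short waves, the so-called ring modes, which
predicts instability for $q<\sqrt2$. Stewartson and Brown \cite{SB}, see also
\cite{SC}, then discovered by formal matched expansions a much weaker instability,
due to {\em centre modes} that are concentrated near the axis and persist up to
$q\approx2.31$. That prediction was confirmed numerically by Heaton \cite{He}, and
the value $2.31$ has since been regarded as the inviscid stability threshold. The
growing modes reported at larger swirl numbers are produced by viscosity
\cite{FJ,LF}; their relation to the inviscid centre modes is discussed in
\cite{FL}.

Rigorous results are recent, and concern the two ends of the parameter range.
Albritton and O\.za\'nski \cite{AO} constructed the ring modes and proved linear
and nonlinear instability for $0<q<\log2/\sqrt{1-\log2}\approx1.251$. In the limit
$q=\infty$ the axial flow disappears and one obtains the Lamb-Oseen vortex. For a
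class of columns without axial flow which includes this example, Gallay and Smets
proved that there is no unstable eigenvalue \cite{GS1}, and that the linearized
evolution grows sub-exponentially in the energy space \cite{GS2}. To our
knowledge, nothing has been proved for the inviscid Batchelor vortex with a large
but finite swirl number.

We show here that there is no stability threshold: the Batchelor vortex is
unstable for all $q\neq0$. Our strategy is to
reduce the linearized system to a scalar equation, to magnify the critical layer,
and to solve the resulting model in terms of special functions. When the critical
layer stays away from the axis, the model is a Bessel equation with no admissible
solution, and this yields resolvent bounds by the method of \cite{GS2}. When the layer collapses onto the
axis, the model is instead a hypergeometric equation, which does have admissible
solutions. These are neutral at leading order, and whether they grow depends on
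the sign of a connection coefficient. The main new observation is that, for long
waves, this coefficient {\em does not depend on the axial flow}, and that its
sign {\em oscillates} with the angular Fourier mode. Unstable modes are therefore
present whatever the swirl number.

To state the results, we consider the Euler equations
\begin{equation}\label{eq:Euler}
  \partial_t u+(u\cdot\nabla)u \,=\, -\nabla p\,,\qquad \div u \,=\, 0\,,
\end{equation}
and the stationary solution given in cylindrical coordinates $(r,\theta,z)$ by
\begin{equation}\label{eq:column}
  \bar u \,=\, r\Omega(r)\,e_\theta+U(r)\,e_z\,,\qquad
  \Omega(r) \,=\, \frac{1-e^{-r^2}}{r^2}\,.
\end{equation}
Its axial vorticity is $W=r\Omega'+2\Omega=2e^{-r^2}$. Up to a rescaling of time,
the Batchelor vortex corresponds to $U(r)=q^{-1}e^{-r^2}$. We allow for more
general axial flows.

\smallskip\noindent{\bf Assumption H:} {\em We have $U(r)=\cU(r^2)$, where
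$\cU:[0,\infty)\to\R$ is smooth, rapidly decreasing with all its derivatives, and
real analytic near the origin. Moreover $\epsilon:=-\cU'(0)>0$.}

\smallskip
The case $\cU'(0)>0$ reduces to this one by the reflection $z\mapsto-z$. For the
Batchelor vortex we may thus suppose that $q>0$, and then $\epsilon=1/q$.

The linearization of \eqref{eq:Euler} at $\bar u$ is $\partial_tu=Lu$, where
$Lu=-\PP\bigl((\bar u\cdot\nabla)u+(u\cdot\nabla)\bar u\bigr)$ and $\PP$ is the
Leray projection. Since $\bar u$ is bounded with all its derivatives, $L$
generates a strongly continuous group on divergence-free vector fields in $L^2$,
and in every Sobolev space $H^l$. On perturbations whose cylindrical components
are proportional to $e^{im\theta+ikz}$, with $m\in\Z$ and $k\in\R$, it acts as a
bounded operator $L_{m,k}$ in the space
\[
  X_{m,k} \,=\, \Bigl\{u\in L^2(\R_+,r\dd r)^3\,\Big|\,
  \partial_r^*u_r+\frac{im}{r}u_\theta+iku_z=0\Bigr\}\,,\qquad
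  \partial_r^* \,=\, \partial_r+\frac1r\,.
\]
For $m\ge2$ we use throughout the notation
\begin{equation}\label{eq:muN}
  \mu \,=\, \sqrt{m^2+8}\,,\qquad
  N(\nu) \,=\, \Bigl(\nu+\frac{m+\mu}{2}\Bigr)\Bigl(\nu+1+\frac{m+\mu}{2}\Bigr)\,.
\end{equation}
Note that $\mu$ is not an integer. Our main result is the following.

\begin{thm}\label{thm:main}
There exists a set $\cM$ of integers $m\ge2$, containing at least one of any four
consecutive sufficiently large integers, with the following property. Let $U$
satisfy assumption H and let $m\in\cM$. If $\beta>0$ is small enough and
$k=-\beta m$, the operator $L_{m,k}$ has infinitely many eigenvalues with positive
real part. More precisely, it has eigenvalues $(s_j)_{j\ge0}$ such that
\begin{equation}\label{eq:sj}
\begin{split}
  \Re s_j \,&=\, d_{m,j}\,(4\epsilon\beta)^{1+\mu}\,\bigl(1+o(1)\bigr)\,,\\
  \Im s_j \,&=\, -m-kU(0)+\frac{2\epsilon|k|}{N(j)}\,\bigl(1+o(1)\bigr)\,,
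\end{split}
\end{equation}
as $\beta\to0$, uniformly in $j$. The constants $d_{m,j}$ are positive and
independent of $U$, and $j^3d_{m,j}$ has a positive limit as $j\to\infty$.
\end{thm}

For the nonlinear problem we work in the domain
$\DD_\beta=\R^2\times\bigl(\R/\frac{2\pi}{\beta}\Z\bigr)$. We denote by $X_\beta$
the space of {\em helical} perturbations, namely the divergence-free fields in
$L^2(\DD_\beta)^3$ whose cylindrical components depend only on $r$ and
$\theta-\beta z$. The vertical average of a vector field $u$ is written
$\langle u\rangle$.

\begin{thm}\label{thm:nonlin}
Let $U$ satisfy assumption H, and let $\beta>0$ be small enough.\\[1mm]
1) The operator $L$ in $X_\beta$ has an eigenvalue of maximal real part $a_*>0$.
For any $a>a_*$ there exists $C>0$ such that
$\|e^{tL}\|_{X_\beta\to X_\beta}\le Ce^{at}$ for all $t\ge0$.\\[1mm]
2) There exist $\delta_0>0$ and a real vector field $u_*\in X_\beta$, which
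belongs to $H^l(\DD_\beta)$ for all $l$, such that the following holds. For any
$\delta\in(0,\delta_0)$, the smooth solution of \eqref{eq:Euler} with initial data
$\bar u+\delta u_*$ exists up to time $T=a_*^{-1}\log(\delta_0/\delta)$, and
\begin{equation}\label{eq:escape}
  \|u(T)-\bar u\|_{L^2(\DD_\beta)} \,\ge\,
  \|u(T)-\langle u(T)\rangle\|_{L^2(\DD_\beta)} \,\ge\, \frac{\delta_0}{2}\,.
\end{equation}
\end{thm}

\begin{rem}
The eigenvalues \eqref{eq:sj} exist for a whole interval of wave numbers $k$. By
Plancherel's theorem, the norm of $e^{tL}$ in the energy space on $\R^3$ therefore
grows exponentially. Thus the conclusion of \cite{GS2} for the Lamb-Oseen vortex
does not survive the addition of an arbitrarily small axial flow satisfying
assumption H.
\end{rem}

\begin{rem}
The instability is very weak, since the growth rates are of order
$|k|^{1+\sqrt{m^2+8}}$, and it is not surprising that it has escaped numerical
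detection. The set $\cM$ is defined in \eqref{eq:Mdef} below through an explicit
ordinary differential equation. Our proof describes it for large $m$, but does
not identify its smallest element.
\end{rem}

\begin{rem}
It is proved in \cite{AO} that an unstable eigenvalue of a vortex column implies
nonlinear instability in $L^\infty$, and the authors expect that a different
argument should give a similar statement in the energy space.
Theorem~\ref{thm:nonlin} provides such a statement for the flows
\eqref{eq:column}.
\end{rem}

In Section~\ref{sec2} we derive the scalar equation and deduce both theorems from
three propositions. The first one, proved in Section~\ref{sec3}, determines the
sign of the connection coefficient for large $m$. The second one, proved in
Section~\ref{sec4}, produces unstable eigenvalues when that sign is negative. The
third one is a uniform resolvent bound for helical perturbations, and is proved
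in Section~\ref{sec5}. Two auxiliary lemmas are established in the Appendix.

\section{Main steps of the proof}\label{sec2}

Unless otherwise stated, we assume that $m\ge1$ and $k=-\beta m$ with $\beta>0$.
For functions of $r$, the $L^2$ norm is taken with respect to the measure
$r\dd r$.

\subsection{Reduction to a scalar equation}\label{sec21}

Let $\Re s>0$, and define $\Lambda=\Omega-\beta U$ and $\gamma=s+im\Lambda$. For
$u,f\in X_{m,k}$, the equation $(s-L_{m,k})u=f$ means that
\begin{equation}\label{eq:system}
\begin{split}
  \gamma u_r-2\Omega u_\theta \,&=\, -\partial_rp+f_r\,,\\
  \gamma u_\theta+Wu_r \,&=\, -\tfrac{im}{r}p+f_\theta\,,\\
  \gamma u_z+U'u_r \,&=\, -ikp+f_z\,,
\end{split}
\end{equation}
for some pressure $p$ such that $\partial_rp$, $mp/r$, and $kp$ belong to $L^2$.
We denote
\[
  \cA \,=\, \frac{r^2}{m^2+k^2r^2}\,,\qquad G \,=\, \frac{mW}{r}+kU'\,,\qquad
  f_* \,=\, \cA\Bigl(\frac{im}{r}f_\theta+ikf_z\Bigr)\,,
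\]
and we introduce the functions
\begin{equation}\label{eq:B12}
  \cB_1 \,=\, r\partial_r\Bigl(\frac{W-\beta rU'}{1+\beta^2r^2}\Bigr)\,,\qquad
  \cB_2 \,=\, \frac{2\beta r\Omega\,(\beta rW+U')}{1+\beta^2r^2}\,,
\end{equation}
which are independent of $m$ and tend to zero as $r\to0$ and as $r\to\infty$. Let
$\cH$ be the Hilbert space of functions on $\R_+=(0,\infty)$ with norm
\[
  \|v\|_\cH^2 \,=\, \|\cA^{1/2}\partial_r^*v\|_{L^2}^2+\|v\|_{L^2}^2\,.
\]
As $\cA\le r^2$, truncation and regularization show that $C_c^\infty(\R_+)$ is
dense in $\cH$. The next lemma gives the Howard-Gupta equation \cite{HG} with a
source term; the case $U=0$ is treated in \cite[Section~4.1]{GS2}.

\begin{lem}\label{lem:scalar}
Let $f\in X_{m,k}$ and $\Re s\ge a>0$. The map $u\mapsto v=u_r$ is a bijection
between the solutions $u\in X_{m,k}$ of $(s-L_{m,k})u=f$ and the solutions
$v\in\cH$ of
\begin{equation}\label{eq:scalar}
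  -\partial_r\bigl(\cA\,\partial_r^*v\bigr)
  +\Bigl(1+\frac{i\cB_1}{m\gamma}+\frac{\cB_2}{\gamma^2}\Bigr)v \,=\, \cF\,,
\end{equation}
where $\cF=\partial_r(f_*/\gamma)+f_r/\gamma+(2\Omega f_\theta+iGf_*)/\gamma^2$.
Moreover
\begin{equation}\label{eq:equiv}
  \|\cF\|_{\cH^*} \,\le\, C\|f\|_{L^2}\,,\qquad
  \|u\|_{L^2} \,\le\, C\bigl(\|v\|_\cH+\|f\|_{L^2}\bigr)\,,
\end{equation}
where $C$ depends only on $a$ and $U$.
\end{lem}

\begin{proof}
Given the last two lines of \eqref{eq:system}, the incompressibility condition is
equivalent to
\begin{equation}\label{eq:p}
  p \,=\, \cA\bigl(-\gamma\,\partial_r^*v+iGv\bigr)-f_*\,,
\end{equation}
and the first line is equivalent to
\[
  \gamma v+\frac{2\Omega}{\gamma}\Bigl(Wv+\frac{im}{r}p-f_\theta\Bigr)
  +\partial_rp \,=\, f_r\,.
\]
We insert \eqref{eq:p} into this relation and divide by $\gamma$. Since
$\gamma'+2im\Omega/r=iG$, the terms proportional to $\cA\partial_r^*v$ cancel, and
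we find \eqref{eq:scalar} with $\cB_1=mr\partial_r(\cA G/r)$ and
$\cB_2=2\Omega(W-m\cA G/r)$, in agreement with \eqref{eq:B12}.

Next, $\cA^{1/2}(m/r,k)$ and $\cA^{1/2}(k,-m/r)$ form an orthonormal basis of
$\R^2$, in which the coordinates of $(u_\theta,u_z)$ are
\[
  i\cA^{1/2}\partial_r^*v\qquad\hbox{and}\qquad
  \frac{\cA^{1/2}}{\gamma}\Bigl(k(f_\theta-Wv)-\frac mr(f_z-U'v)\Bigr)\,.
\]
Hence $v$ belongs to $\cH$ and determines $u$, and the second bound in
\eqref{eq:equiv} holds because $|\gamma|\ge a$. The first bound follows from
$|f_*|\le\cA^{1/2}|f|$ and $\cA^{1/2}|G|\le|W|+|U'|$. Conversely, if $v\in\cH$
solves \eqref{eq:scalar}, we define $p$ by \eqref{eq:p}, so that
$\cA^{-1/2}p\in L^2$, and then $u_\theta,u_z\in L^2$ by the last two lines of
\eqref{eq:system}. The computation above shows that $u\in X_{m,k}$ and that the
first line holds, which implies in turn that $\partial_rp\in L^2$.
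\end{proof}

For the eigenvalue problem it is convenient to use the variable $x=r^2$. We set
\[
  s \,=\, -imc\,,\qquad \phi(x) \,=\, rv(r)\,,\qquad
  \Theta(x) \,=\, \frac{1-e^{-x}}{x}\,,\qquad \lambda \,=\, \Theta-\beta\,\cU\,.
\]
Then $\Re s=m\Im c$, and equation \eqref{eq:scalar} with $\cF=0$ becomes
\begin{equation}\label{eq:eig}
  -\bigl(P\phi'\bigr)'+\Bigl(\frac{m^2}{4x}+\frac{b_1(x)}{\lambda(x)-c}
  +\frac{\beta\,b_2(x)}{(\lambda(x)-c)^2}\Bigr)\phi \,=\, 0\,,\qquad x>0\,,
\end{equation}
where
\[
  P \,=\, \frac{x}{1+\beta^2x}\,,\qquad
  b_1 \,=\, \Bigl(\frac{e^{-x}-\beta x\,\cU'}{1+\beta^2x}\Bigr)'\,,\qquad
  b_2 \,=\, -\frac{\Theta\,(\cU'+\beta e^{-x})}{1+\beta^2x}\,.
\]

\subsection{The connection coefficient}\label{sec22}

We look for eigenvalues in the regime where $\beta\to0$ and $c\to\Theta(0)=1$. At
the limit the axial flow disappears from \eqref{eq:eig}, which reads
\begin{equation}\label{eq:outer}
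  (x\partial_x)^2\phi \,=\, \Bigl(\frac{\mu^2}{4}+V(x)\Bigr)\phi\,,\qquad
  V(x) \,=\, \frac{x^2}{1+(x-1)e^x}-2\,.
\end{equation}
The function $V$ is meromorphic, with $V(0)=0$ and $-2<V(x)<0$ for $x>0$. The
exponent $\mu$ is familiar from the study of planar perturbations of vortices
\cite{BG}. If $m\ge2$, then $\mu\notin\Z$ and \eqref{eq:outer} has two Frobenius
solutions
\[
  \phi_\pm(x) \,=\, x^{\pm\mu/2}\,h_\pm(x)\,,
\]
where $h_\pm$ are holomorphic near the origin, real on the real axis, and satisfy
$h_\pm(0)=1$.

Since $V+2$ decays exponentially at $+\infty$, there is also a real solution
$\phi_\infty$, unique up to a factor, which behaves like $x^{-m/2}$ as
$x\to+\infty$. As $\mu^2/4+V>0$, its square is a convex function of $\log x$. It
follows that $\phi_\infty^2$ is nonincreasing and does not vanish, so that
$\phi_\infty$ is not a multiple of $\phi_+$. We can thus normalize it by
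\begin{equation}\label{eq:Cm}
  \phi_\infty \,=\, \phi_-+C_m\,\phi_+\,,\qquad C_m\in\R\,,
\end{equation}
and we define
\begin{equation}\label{eq:Mdef}
  D_m \,=\, C_m\sin(\pi\mu)\,,\qquad \cM \,=\, \{m\ge2\,|\,D_m<0\}\,.
\end{equation}
The poles of $V$ are the points $x=-y$, where $y\neq0$ solves $e^y=1+y$. None of
them is real, and this is what makes the sign of $D_m$ oscillate.

\begin{prop}\label{prop:sign}
Among the solutions of $e^y=1+y$ with $\Im y>0$, there is a unique one $y_1$ of
smallest modulus, and $\pi/3<\arg y_1<\pi/2$. As $m\to\infty$,
\begin{equation}\label{eq:Dasym}
  \mu D_m \,=\, -2\pi\Re\bigl((1+y_1)\,y_1^{-\mu}\bigr)+o\bigl(|y_1|^{-\mu}\bigr)\,.
\end{equation}
\end{prop}

\subsection{Unstable centre modes}\label{sec23}

When $\beta$ and $c-1$ are small, equation \eqref{eq:eig} has two nearby singular
points, namely the origin and the critical point $x_0$ where $\lambda(x_0)=c$. At
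the scale $|x_0|$ it is close to a hypergeometric equation, whose regular
solution has to be matched with \eqref{eq:Cm}. This leads to the following
criterion.

\begin{prop}\label{prop:modes}
Assume that $U$ satisfies assumption H, that $m\ge2$, and that $D_m<0$. For small
$\beta>0$, the operator $L_{m,-\beta m}$ has eigenvalues $(s_j)_{j\ge0}$ which
satisfy \eqref{eq:sj} uniformly in $j$, with
\begin{equation}\label{eq:dmj}
  d_{m,j} \,=\, \frac{m\,|D_m|}{2\,\Gamma(\mu)\Gamma(1+\mu)}\,
  \frac{\Gamma(j+1+\mu)\,\Gamma(j+m+1+\mu)}{j!\,(j+m)!}\,
  \frac{N'(j)}{N(j)^{2+\mu}}\,.
\end{equation}
\end{prop}

\noindent{\bf End of the proof of Theorem~\ref{thm:main}.}
Let $\vartheta=\arg y_1$. As $\vartheta<\pi<3\vartheta$, the four points
$\alpha+l\vartheta$, $0\le l\le3$, cannot all lie in the set where the cosine is
nonpositive. By continuity and periodicity,
$\max_l\cos(\alpha+l\vartheta)$ is therefore bounded from below by a positive
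constant, uniformly in $\alpha\in\R$. Now
\[
  \Re\bigl((1+y_1)y_1^{-\mu}\bigr) \,=\,
  |1+y_1|\,|y_1|^{-\mu}\cos\bigl(\mu\vartheta-\arg(1+y_1)\bigr)\,,
\]
and $\mu=m+o(1)$. Thus \eqref{eq:Dasym} shows that $\cM$ contains one of any four
consecutive large integers. For $m\in\cM$ we apply Proposition~\ref{prop:modes}.
By Stirling's formula $j^3d_{m,j}$ has a positive limit. For small $\beta$ the
numbers $\Re s_j$ are thus positive and tend to zero as $j\to\infty$, so that
infinitely many of them are distinct. \QED

\subsection{Growth bound and nonlinear instability}\label{sec24}

Since $-\Theta'(x)=\int_0^1\tau e^{-\tau x}\dd\tau$ is bounded from below by a
positive multiple of $(1+x)^{-2}$, assumption H implies that, for small $\beta$,
\begin{equation}\label{eq:mono}
  \Lambda'(r) \,<\, 0\,,\qquad\hbox{for all } r>0\,.
\end{equation}

\begin{prop}\label{prop:res}
Fix $\beta>0$ such that \eqref{eq:mono} holds, and let $a>0$.\\[1mm]
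1) For any $m\ge1$, the spectrum of $L_{m,-\beta m}$ in the half-plane
$\{\Re s\ge a\}$ consists of finitely many eigenvalues.\\[1mm]
2) There exists $m_0\ge1$ such that this part of the spectrum is empty for
$m\ge m_0$, and
\[
  \sup_{m\ge m_0}\,\sup_{\Re s\ge a}\,
  \bigl\|(s-L_{m,-\beta m})^{-1}\bigr\| \,<\, \infty\,.
\]
\end{prop}

\noindent{\bf End of the proof of Theorem~\ref{thm:nonlin}.}
The operator $L$ in $X_\beta$ is the orthogonal sum of the operators
$L_{m,-\beta m}$ for $m\in\Z$. We have $L_{0,0}=0$, and negative values of $m$
correspond to positive ones by complex conjugation. By Theorem~\ref{thm:main}
there is an unstable eigenvalue, and Proposition~\ref{prop:res} implies that the
supremum $a_*>0$ of the real parts of the eigenvalues is attained. If $a>a_*$, the
resolvent of $L$ is uniformly bounded on $\{\Re s\ge a\}$. Indeed, the modes
$|m|\ge m_0$ are controlled by Proposition~\ref{prop:res}, and each of the
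remaining operators is bounded and has no spectrum in that closed half-plane. In
a Hilbert space, such a resolvent bound implies that $\|e^{tL}\|\le Ce^{at}$ for
$t\ge0$, by the Gearhart-Pr\"uss theorem \cite[Theorem~V.1.11]{EN}. This proves the
first assertion.

For the second one we use Grenier's method \cite{Gr}. By Lemma~\ref{lem:sobolev}
in the Appendix, the bound on $e^{tL}$ also holds in $X_\beta\cap H^l$ for all $l$,
and the unstable eigenfunctions belong to all these spaces. Let $\Psi$ be an
eigenfunction in a Fourier sector $m\ge1$, with eigenvalue $s$ such that
$\Re s=a_*$. We set $u_1(t)=\Re(e^{st}\Psi)$ and $u_*=u_1(0)$. Then
$\langle u_1\rangle=0$, and we can normalize $\Psi$ so that
$\|u_1(t)\|_{L^2}=e^{a_*t}$. For $j\ge2$ we define helical fields $u_j$ by
\[
  \partial_tu_j \,=\, Lu_j-\sum_{i=1}^{j-1}\PP\,(u_i\cdot\nabla)u_{j-i}\,,\qquad
  u_j(0) \,=\, 0\,.
\]
Using Duhamel's formula and the semigroup bound with $a=3a_*/2$, we obtain by
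induction $\|u_j(t)\|_{H^l}\le C_{j,l}\,e^{ja_*t}$ for all $j,l$ and all $t\ge0$.

Let $u_{\rm app}=\sum_{j=1}^M\delta^ju_j$ and $\rho(t)=\delta e^{a_*t}$. As long as
$\rho\le1$, the field $\bar u+u_{\rm app}$ solves \eqref{eq:Euler} up to an error
of size $C_M\rho^{M+1}$ in $H^3$. We write the exact solution, which exists and
remains smooth as long as $u-\bar u$ is bounded in $H^3$, in the form
$u=\bar u+u_{\rm app}+w$. Then $w(0)=0$, and the usual energy estimate gives
\[
  \frac{\rm d}{{\rm d}t}\|w\|_{H^3} \,\le\,
  C_0\bigl(1+\|u_{\rm app}\|_{H^4}+\|w\|_{H^3}\bigr)\|w\|_{H^3}+C_M\rho^{M+1}\,,
\]
where $C_0$ depends only on $\bar u$ and $\beta$. We fix $M\ge1$ such that
$(M+1)a_*>3C_0$, and we take $\delta_0\le1$ so small that
$\|u_{\rm app}\|_{H^4}\le1$ when $\rho\le\delta_0$. As long as $\rho\le\delta_0$ and
$\|w\|_{H^3}\le1$, Gr\"onwall's lemma yields $\|w\|_{H^3}\le C\rho^{M+1}$, with $C$
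independent of $\delta$ and $\delta_0$. If $\delta_0$ is small enough, this bound
therefore holds up to time $T$, at which $\rho=\delta_0$. We conclude that
$\|u(T)-\bar u-\delta u_1(T)\|_{L^2}\le C\delta_0^2$, and \eqref{eq:escape} follows
when $C\delta_0\le1/2$. \QED

\section{Asymptotics of the connection coefficient}\label{sec3}

In this section we prove Proposition~\ref{prop:sign}. The quantity $D_m$ is
exponentially small, and we compute it by moving to the complex plane, as is
classically done for the reflection of waves above a potential barrier
\cite{PK}. The estimates along complex paths are of the type used in
Liouville-Green theory \cite[Chapter~6]{Ol}.

\subsection{The poles of the potential}\label{sec31}

\begin{lem}\label{lem:roots}
The equation $e^y=1+y$ has nonzero solutions. They are simple and not real, and
two of them have the same modulus only if they are equal or complex conjugate.
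Those in the upper half-plane satisfy $\Im y>2\pi$ and $\pi/3<\arg y<\pi/2$.
\end{lem}

\begin{proof}
Let $y=a+ib$ be a nonzero solution. It is simple because $e^y-1=y\neq0$, and
$b\neq0$ by strict convexity of the exponential. The identity
$\int_0^1e^{\tau y}\dd\tau=1$ forces $a>0$. Taking moduli in the equation we find
$|y|^2=e^{2a}-1-2a$, so that $|y|$ determines $a$, hence $|b|$. If $b>0$, then
$b-\arg(1+y)\in2\pi\Z$ and $0<\arg(1+y)<b$, which gives $b>2\pi$. If we had
$b\le\sqrt3\,a$, it would follow that $a>3$ and $e^a=|1+y|\le1+2a$, which is
impossible. Finally, along the curve $b=(e^{2a}-(1+a)^2)^{1/2}$, $a\ge0$, the
quantity $b-\arg(1+y)$ varies continuously from $0$ to $+\infty$, and we obtain a
solution when it equals $2\pi$.
\end{proof}

This proves the first claim in Proposition~\ref{prop:sign}. We fix $R>|y_1|$ such
that $y_1$ and $\bar y_1$ are the only nonzero solutions of modulus at most $R$.
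In the rest of this section we use the variable $\xi=\log x$, in which
\eqref{eq:outer} reads
\begin{equation}\label{eq:xi}
  \phi'' \,=\, \Bigl(\frac{\mu^2}{4}+V(e^\xi)\Bigr)\phi\,.
\end{equation}
Let $\xi_*=\log R$. In the half-strip $\{\Re\xi\le\xi_*\,,~0\le\Im\xi\le\pi\}$ the
potential has a single pole
\[
  \xi_1 \,=\, \log|y_1|+i(\pi-\arg y_1)\,,\qquad x_1 \,:=\, e^{\xi_1} \,=\, -\bar y_1\,,
\]
which lies inside the rectangle with vertices $0$, $\xi_*$, $\xi_*+i\pi$, $i\pi$.
The residue of $V$ at $x_1$ is $x_1e^{-x_1}$, so that the residue of $V(e^\xi)$ at
$\xi_1$ is $e^{-x_1}=1+\bar y_1$.

\subsection{Estimates along complex paths}\label{sec32}

We write $\phi_\infty=e^{-\mu\xi/2}h(\xi)$, so that $h(\xi)\to1$ as
$\xi\to-\infty$ by \eqref{eq:Cm}.

\begin{lem}\label{lem:paths}
Consider a fixed polygonal path in the half-strip, which starts at $\xi_*$, avoids
$\xi_1$, and along which $\Re\xi$ is nonincreasing. As $m\to\infty$, the analytic
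continuation of $h$ satisfies $h=1+\cO(1/\mu)$ and $h'=\cO(1)$ on that path. On
the segment from $\xi_*$ to $\xi_1$ we have $h=1+\cO(\mu^{-1}\log\mu)$, uniformly
up to the endpoint.
\end{lem}

\begin{proof}
On the real axis, the function $w=\phi_\infty'/\phi_\infty$ is finite and
nonpositive, and satisfies $m^2/4\le w'+w^2\le\mu^2/4$. If $w>-m/2$ at some point,
then $w$ later becomes positive, and if $w<-\mu/2$ it blows up. Both cases being
excluded, we have $0\le h'/h\le(\mu-m)/2\le1$ on $\R$.

Since $h''-\mu h'=V(e^\xi)h$, along any path starting at $\xi_*$ we have
\begin{equation}\label{eq:volt}
  h(\xi) \,=\, h(\xi_*)+\frac{e^{\mu(\xi-\xi_*)}-1}{\mu}\,h'(\xi_*)
  +\int_{\xi_*}^\xi\frac{e^{\mu(\xi-\zeta)}-1}{\mu}\,V(e^\zeta)h(\zeta)\dd\zeta\,.
\end{equation}
If $\Re\xi$ is nonincreasing, the exponentials have modulus at most one. If in
addition the potential is integrable along the path, we deduce that
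$h=h(\xi_*)(1+\cO(1/\mu))$, and differentiating \eqref{eq:volt} we find
$h'=\cO(h(\xi_*))$. This applies in particular to the half-line
$(-\infty,\xi_*]$, because $V(0)=0$. Hence $h(\xi_*)=1+\cO(1/\mu)$, and the first
assertion follows.

On the segment from $\xi_*$ to $\xi_1$, we have $|V(e^\zeta)|\le C/|\zeta-\xi_1|$
and $|\xi-\zeta|\le|\xi_1-\zeta|$ in \eqref{eq:volt}. The factor multiplying
$h(\zeta)$ is thus bounded by $C\min\{1,(\mu|\zeta-\xi_1|)^{-1}\}$. The integral of
this function is $\cO(\mu^{-1}\log\mu)$, and we conclude in the same way.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:sign}}\label{sec33}

We continue $\phi_\infty$ from $\xi_*$ to $i\pi$ along the boundary of the rectangle
in two ways. Let $\phi_{\rm in}$ be the solution obtained by passing through the
vertex $0$, and $\phi_{\rm out}$ the one obtained by passing through $\xi_*+i\pi$.
By Lemma~\ref{lem:paths}, both are equal to $e^{-i\pi\mu/2}(1+o(1))$ at $i\pi$. We
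denote by $w_{\rm in}$, $w_{\rm out}$ their logarithmic derivatives at that point.
Since the potential is real and regular on the line $\Im\xi=\pi$, the flux
$\Im(\bar\phi\phi')$ of any solution of \eqref{eq:xi} is constant along that line.

The Frobenius series converge for $\Re\xi<\log|y_1|$, so that $\phi_{\rm in}$ is
given by \eqref{eq:Cm}. For real $\tau\le0$ we have
$\phi_\pm(\tau+i\pi)=e^{\pm i\pi\mu/2}\varphi_\pm(\tau)$, where $\varphi_\pm$ are
real and $\varphi_-\varphi_+'-\varphi_-'\varphi_+=\mu$. The flux of $\phi_{\rm in}$
is therefore exactly $\mu C_m\sin(\pi\mu)$. The flux of $\phi_{\rm out}$, evaluated
at $\xi_*+i\pi$, is $R^{-\mu}\Im(\bar hh')=\cO(R^{-\mu})$. Thus
\begin{equation}\label{eq:flux}
  \Im w_{\rm in} \,=\, \mu D_m\bigl(1+o(1)\bigr)\,,\qquad
  \Im w_{\rm out} \,=\, \cO(R^{-\mu})\,.
\end{equation}

It remains to compare both continuations. The point $\xi_1$ is a regular singular
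point of \eqref{eq:xi}, with exponents $0$ and $1$. Let $\chi$ be the holomorphic
solution such that $\chi(\xi_1)=0$ and $\chi'(\xi_1)=1$. Any solution $\phi$ has a
finite limit $\phi(\xi_1)$, which is the same for all its branches, and differs
from
\[
  (1+\bar y_1)\,\phi(\xi_1)\,\chi(\xi)\log(\xi-\xi_1)
\]
by a function that is holomorphic near $\xi_1$. As $\phi_{\rm out}$ is obtained
from $\phi_{\rm in}$ by one positive turn around $\xi_1$, we have
$\phi_{\rm out}=\phi_{\rm in}+2\pi i(1+\bar y_1)\phi_\infty(\xi_1)\chi$. Evaluating
the Wronskian at $\xi_1$, we find
\[
  \phi_{\rm out}'\phi_{\rm in}-\phi_{\rm out}\phi_{\rm in}'
  \,=\, 2\pi i\,(1+\bar y_1)\,\phi_\infty(\xi_1)^2\,.
\]
By Lemma~\ref{lem:paths}, $\phi_\infty(\xi_1)^2=e^{-\mu\xi_1}(1+o(1))$. Dividing by
$\phi_{\rm in}(i\pi)\phi_{\rm out}(i\pi)$, we arrive at
\[
  w_{\rm out}-w_{\rm in} \,=\, 2\pi i\,(1+\bar y_1)\,\bar y_1^{-\mu}\,\bigl(1+o(1)\bigr)\,.
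\]
We take the imaginary part and use \eqref{eq:flux}. Since $R>|y_1|$, this gives
\eqref{eq:Dasym}. \QED

\section{Construction of the centre modes}\label{sec4}

We now prove Proposition~\ref{prop:modes}, for fixed $U$ and $m\ge2$. The idea of
matching a hypergeometric solution near the axis with an outer solution goes back
to the formal analysis of Stewartson and Brown \cite{SB}, which concerns the
regime $\beta\approx1/q$; see also \cite{FL}, and \cite{LBP} for the leading order
behavior of long waves. The growth rates we are looking for are smaller than the
frequency shifts by a factor $\beta^\mu$, so that a leading order matching cannot
determine their sign. We avoid this difficulty by conjugating \eqref{eq:eig} {\em
exactly} to a hypergeometric equation, in a neighborhood of the origin whose size
does not depend on $\beta$.

\subsection{The equation near the axis}\label{sec41}

We set $c=\lambda(x_0)$, and we regard $\beta$ and $x_0\in\C$ as independent small
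parameters. The quotient $(\lambda(x)-c)/(x-x_0)$ is holomorphic in
$(x,\beta,x_0)$ near the origin, where it equals $-1/2$. It follows that the
function $w=P^{1/2}\phi$ satisfies $w''=Q_gw$, where
\begin{equation}\label{eq:Qg}
  Q_g(x) \,=\, \frac{m^2-1}{4x^2}+\frac{\kappa}{x(x-x_0)^2}+\frac{g(x)}{x(x-x_0)}\,.
\end{equation}
Here $g$ is holomorphic in $(x,\beta,x_0)$ near the origin, where it equals $2$,
and
\begin{equation}\label{eq:kappa}
  \kappa \,=\, \frac{\beta\,(1+\beta^2x_0)\,b_2(x_0)}{\lambda'(x_0)^2}
  \,=\, 4\epsilon\beta\,\bigl(1+\cO(|\beta|+|x_0|)\bigr)\,.
\end{equation}
Both $g$ and $\kappa$ are real when their arguments are real.

A dilation of $x$ by a factor $\rho$ preserves the form \eqref{eq:Qg}, and replaces
$(g,x_0,\kappa)$ by $(g(\rho\,\cdot),x_0/\rho,\kappa/\rho)$. If we first fix
$\rho>0$ small enough, and then take $(\beta,x_0)$ in a small neighborhood of zero,
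we can therefore apply Lemma~\ref{lem:normal} in the Appendix. It provides a
constant $\eta$ and a holomorphic change of variable $Y(x)$ on the disk
$|x|<\rho$, with the following properties.

\smallskip\noindent
i) $Y$ and $\eta$ depend holomorphically on $(\beta,x_0)$, and $\eta$ is real when
these parameters are real. If $\beta=x_0=0$, then $\eta=2$ and $Y'(0)=1$.

\smallskip\noindent
ii) The functions $Y/x$, $(Y-x_0)/(x-x_0)$, and $Y'$ are holomorphic in the disk,
and differ from $1$ by at most $1/10$.

\smallskip\noindent
iii) The formula
\begin{equation}\label{eq:transfer}
  \phi(x) \,=\, \Bigl(\frac{Y(x)}{P(x)Y'(x)}\Bigr)^{1/2}\psi(Y(x))
\end{equation}
transforms the solutions $\psi$ of the model equation
\begin{equation}\label{eq:model}
  -(Y\psi')'+\Bigl(\frac{m^2}{4Y}+\frac{\eta}{Y-x_0}
  +\frac{\kappa}{(Y-x_0)^2}\Bigr)\psi \,=\, 0
\end{equation}
into solutions of \eqref{eq:eig}. Indeed, \eqref{eq:model} means that
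$Y^{1/2}\psi$ solves $w''=Q_\eta w$.

\smallskip
Equation \eqref{eq:model} has three regular singular points $0$, $x_0$, $\infty$.
We define
\begin{equation}\label{eq:tmu}
  \tmu \,=\, (m^2+4\eta)^{1/2} \,=\, \mu+\cO(|\beta|+|x_0|)\,.
\end{equation}
As $\tmu\notin\Z$, there are two Frobenius solutions at infinity
$\psi_\pm(Y)=Y^{\pm\tmu/2}(1+\cO(1/Y))$, whose series converge for $|Y|>|x_0|$. In
the region $|Y|>\rho/4$ they depend holomorphically on $(\beta,x_0)$, and they
reduce to $Y^{\pm\mu/2}$ when $\beta=x_0=0$. Let $\Phi_\pm$ be the corresponding
solutions \eqref{eq:transfer}, defined near the point $x_*=\rho/2$. When
$\beta=x_0=0$, property i) shows that $x^{\mp\mu/2}\Phi_\pm$ is holomorphic in the
disk and equal to $1$ at the origin, so that $\Phi_\pm=\phi_\pm$.

\subsection{The dispersion relation}\label{sec42}

From now on $\beta$ is real and nonnegative.

\begin{lem}\label{lem:outer}
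There is a function $\tilde C(\beta,x_0)$, continuous for small $\beta\ge0$ and
$x_0\in\C$ and holomorphic in $x_0$, such that $\tilde C(0,0)=C_m$ and the
following holds. If $\beta>0$, the solution $\Phi_-+\tilde C\Phi_+$ of
\eqref{eq:eig}, continued to $[x_*,\infty)$, decays exponentially in $r=\sqrt x$
together with its derivative.
\end{lem}

\begin{proof}
On $[x_*,\infty)$ we have $\Theta\le\Theta(x_*)<1$, so that $\lambda-c$ is bounded
away from zero for small values of the parameters. Thus \eqref{eq:eig} has the
form $-(P\phi')'+(\frac{m^2}{4x}+E)\phi=0$, with $|E(x)|\le Cx^{-3}$ uniformly. When
$E=0$ and $\beta>0$, a solution is $-r\partial_r\bigl(K_m(m\beta r)\bigr)$, where
$K_m$ is the modified Bessel function. It is positive, and it is decreasing
because $(r\partial_r)^2K_m(m\beta r)>0$. Let $\phi_0$ be this solution, normalized
so that $\phi_0(x_*)=1$. As $\beta\to0$ it converges in $C^1_{\rm loc}$ to
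$(x/x_*)^{-m/2}$, which we take as the definition of $\phi_0$ for $\beta=0$.

The product $\phi=\phi_0h$ solves the full equation if
\[
  h(x) \,=\, 1+\int_x^\infty\Bigl(\int_x^y
  \frac{\phi_0(y)^2}{P(\tau)\phi_0(\tau)^2}\dd\tau\Bigr)E(y)h(y)\dd y\,.
\]
The inner integral is at most $Cy$, so that this Volterra equation can be solved
by iteration. Both $h$ and $h'$ are bounded, and by dominated convergence their
values at $x_*$ are continuous in $(\beta,x_0)$ and holomorphic in $x_0$. The same
is therefore true of the coefficients in the decomposition
$\phi=\alpha_-\Phi_-+\alpha_+\Phi_+$. When $\beta=x_0=0$, the solution $\phi$ is a
nonzero multiple of $\phi_\infty$, so that $\alpha_-\neq0$ and
$\alpha_+/\alpha_-=C_m$. We take $\tilde C=\alpha_+/\alpha_-$.
\end{proof}

Let $\tilde N(\nu)$ be defined as $N(\nu)$ in \eqref{eq:muN}, with $\mu$ replaced by
$\tmu$, and let
\[
  \cG(\nu,\tmu) \,=\, \frac{\Gamma(\nu+1+\tmu)\,\Gamma(\nu+m+1+\tmu)}
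  {\Gamma(\nu+1)\,\Gamma(\nu+m+1)}\,.
\]
All complex powers below are principal values.

\begin{lem}\label{lem:disp}
Assume that $\beta>0$ and $x_0$ are small, with $\Im x_0<0$. Suppose that there
exists $\nu\in\C$ with $\Re\nu>-1$ such that
\begin{align}
  \kappa \,&=\, x_0\,\tilde N(\nu)\,, \label{eq:disp1}\\
  \sin(\pi\nu) \,&=\, \tilde C\,\frac{\Gamma(-\tmu)}{\Gamma(\tmu)}\,
  \sin\bigl(\pi(\nu+\tmu)\bigr)\,e^{i\pi\tmu}\,x_0^{\tmu}\,\cG(\nu,\tmu)\,.
  \label{eq:disp2}
\end{align}
Then $s=-im\lambda(x_0)$ is an eigenvalue of $L_{m,-\beta m}$, and $\Re s>0$.
\end{lem}

\begin{proof}
As $\lambda$ is real on the real axis and $\lambda'$ is close to $-1/2$ near the
origin, the numbers $\Im\lambda(x_0)$ and $\Im x_0$ have opposite signs. In
particular $\Re s>0$.

By \eqref{eq:disp1}, the exponents of \eqref{eq:model} at $x_0$ are $\sigma$ and
$1-\sigma$, where $\sigma=-\nu-(m+\tmu)/2$. The solution that is regular at the
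origin is therefore
\[
  \psi_0(Y) \,=\, Y^{m/2}\,(Y-x_0)^\sigma\,
  F\bigl(-\nu,-\nu-\tmu;m+1;Y/x_0\bigr)\,,\qquad Y>0\,,
\]
where $F$ is the hypergeometric function. Since $|\arg(-Y/x_0)|<\pi$, we can use
the connection formula between $0$ and $\infty$ \cite[(15.3.7)]{AS}, which gives
\[
  \frac{(-x_0)^\nu}{m!}\,\psi_0 \,=\,
  \frac{\Gamma(-\tmu)}{\Gamma(-\nu-\tmu)\Gamma(\nu+m+1)}\,\psi_-
  +\frac{\Gamma(\tmu)\,(-x_0)^{-\tmu}}{\Gamma(-\nu)\Gamma(\nu+m+1+\tmu)}\,\psi_+\,.
\]
We have $(-x_0)^\tmu=e^{i\pi\tmu}x_0^\tmu$ because $\Im x_0<0$. In view of the
reflection formula $1/\Gamma(-\zeta)=-\sin(\pi\zeta)\Gamma(1+\zeta)/\pi$, relation
\eqref{eq:disp2} thus asserts that $\psi_0$ is a multiple of
$\psi_-+\tilde C\psi_+$.

The curve $Y((0,x_*])$ need not be real. However, by property ii), the homotopy
$x+\tau(Y(x)-x)$, $\tau\in[0,1]$, avoids $0$ and $x_0$ for $x\in(0,x_*]$, and its
endpoint stays close to $x_*$. The continuation of $\psi_0$ along that curve is
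therefore the same multiple of $\psi_-+\tilde C\psi_+$. By \eqref{eq:transfer} and
Lemma~\ref{lem:outer}, we obtain a nontrivial solution $\phi$ of \eqref{eq:eig} on
$\R_+$ which decays exponentially in $r$, and such that $x^{-m/2}\phi$ is analytic
at the origin. Hence $v=\phi(r^2)/r$ belongs to $\cH$, and Lemma~\ref{lem:scalar}
gives the result.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:modes}}\label{sec43}

We first solve \eqref{eq:disp1} for $x_0$. In the half-plane $\Re\nu>-1$, both
factors of $N(\nu)$ have real part larger than one. By \eqref{eq:kappa} and
\eqref{eq:tmu}, equation \eqref{eq:disp1} takes the form
\[
  x_0 \,=\, \frac{\kappa}{\tilde N(\nu)} \,=\,
  \frac{4\epsilon\beta}{N(\nu)}\,\bigl(1+\cO(\beta+|x_0|)\bigr)\,,
\]
uniformly in $\nu$, for $x_0$ in a fixed small disk. If $\beta$ is small, Rouch\'e's
theorem gives a unique solution $x_0(\nu)$ in that disk. It is holomorphic in
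$\nu$, and by uniqueness it is {\em real when $\nu$ is real}. Setting
$c(\nu)=\lambda(x_0(\nu))$, we have
\begin{equation}\label{eq:x0c}
  x_0(\nu) \,=\, \frac{4\epsilon\beta}{N(\nu)}\bigl(1+\cO(\beta)\bigr)\,,\qquad
  c(\nu) \,=\, \lambda(0)-\frac{2\epsilon\beta}{N(\nu)}\bigl(1+e(\nu)\bigr)\,,
\end{equation}
where $e$ is holomorphic and $e=\cO(\beta)$ in the whole half-plane.

Let $j\ge0$ be an integer, and let $\nu=j+\tau$ with $|\tau|\le1/4$. All estimates
below are uniform in $j$. By Cauchy's inequality $e'(\nu)=\cO(\beta/(1+j))$,
whereas $|N'(\nu)/N(\nu)|$ is comparable to $1/(1+j)$. Hence
\begin{equation}\label{eq:cprime}
  c'(\nu) \,=\, \frac{2\epsilon\beta N'(\nu)}{N(\nu)^2}\,\bigl(1+\cO(\beta)\bigr)\,.
\end{equation}

We next solve \eqref{eq:disp2} with $x_0=x_0(\nu)$, disregarding for the moment the
sign of $\Im x_0$. Since $|\arg N(\nu)|<\pi/4$, we have $\Re x_0>0$, and the
equation can be written
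\begin{equation}\label{eq:tau}
  \sin(\pi\tau) \,=\, \tilde C\,\frac{\Gamma(-\tmu)}{\Gamma(\tmu)}\,
  \sin\bigl(\pi(\tau+\tmu)\bigr)\,e^{i\pi\tmu}\,
  \bigl(x_0N(\nu)\bigr)^{\tmu}\,\cK(\nu,\tmu)\,,
\end{equation}
where $\cK(\nu,\tmu)=\cG(\nu,\tmu)N(\nu)^{-\tmu}$. The right-hand side is
holomorphic in $\tau$. By Stirling's formula, $|\cK|$ is bounded from above and
from below for $|\tau|\le1/4$ and $|\tmu-\mu|\le1$. As $\tmu=\mu+\cO(\beta)$, we
deduce from Cauchy's inequality and from \eqref{eq:x0c} that
\[
  \cK(\nu,\tmu) \,=\, \cK(j,\mu)\bigl(1+\cO(|\tau|+\beta)\bigr)\,,\qquad
  \bigl(x_0N(\nu)\bigr)^{\tmu} \,=\, (4\epsilon\beta)^\mu
  \bigl(1+\cO(\beta|\log\beta|)\bigr)\,.
\]
In particular the right-hand side of \eqref{eq:tau} is $\cO(\beta^\mu)$. By
Rouch\'e's theorem, \eqref{eq:tau} has a unique solution $\tau_j$ in the disk
$|\tau|<1/4$, and $\tau_j=\cO(\beta^\mu)$. We insert this information into
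\eqref{eq:tau}, and we use the facts that $\tilde C\to C_m\neq0$ and
$\Gamma(-\mu)\sin(\pi\mu)=-\pi/\Gamma(1+\mu)$. The result is
\[
  \tau_j \,=\, -\frac{\cK(j,\mu)\,(4\epsilon\beta)^\mu}{\Gamma(\mu)\Gamma(1+\mu)}\,
  \bigl(C_m\,e^{i\pi\mu}+o(1)\bigr)\,.
\]
Since $\Im(C_me^{i\pi\mu})=D_m<0$, it follows that
\begin{equation}\label{eq:Imtau}
  \Im\tau_j \,=\, \frac{|D_m|\,\cK(j,\mu)}{\Gamma(\mu)\Gamma(1+\mu)}\,
  (4\epsilon\beta)^\mu\,\bigl(1+o(1)\bigr) \,>\, 0\,.
\end{equation}

Finally, $c(j+\Re\tau_j)$ is real. Integrating \eqref{eq:cprime} along the vertical
segment from $j+\Re\tau_j$ to $j+\tau_j$, we obtain
\begin{equation}\label{eq:Imc}
  \Im c(j+\tau_j) \,=\, \frac{2\epsilon\beta N'(j)}{N(j)^2}\,(\Im\tau_j)\,
  \bigl(1+o(1)\bigr) \,>\, 0\,.
\end{equation}
Therefore $\Im x_0(j+\tau_j)<0$, and Lemma~\ref{lem:disp} shows that
$s_j=-im\,c(j+\tau_j)$ is an eigenvalue. As $m\lambda(0)=m+kU(0)$, the formulas
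\eqref{eq:sj}, \eqref{eq:dmj} follow from \eqref{eq:x0c}, \eqref{eq:Imtau}, and
\eqref{eq:Imc}. \QED

\begin{rem}
The axial flow enters through the sign of $\kappa$ in \eqref{eq:kappa}. If $U=0$,
then $\kappa\approx-4\beta^2$ and the point $x_0$ lies on the negative real axis.
There is then no critical layer, and the matching involves only real quantities,
in agreement with the stability result of \cite{GS1}.
\end{rem}

\section{Resolvent bounds for helical perturbations}\label{sec5}

This section contains the proof of Proposition~\ref{prop:res}. We denote
$\cV_s=i\cB_1/(m\gamma)+\cB_2/\gamma^2$. In weak form, equation \eqref{eq:scalar}
reads
\begin{equation}\label{eq:weak}
  (v,\varphi)_\cH+\int_0^\infty\cV_s\,v\,\bar\varphi\,r\dd r \,=\, \cF(\varphi)\,,
  \qquad\hbox{for all }\varphi\in\cH\,.
\end{equation}

\subsection{A fixed Fourier mode}

Bounded subsets of $\cH$ are relatively compact in $L^2_{\rm loc}(\R_+)$, and the
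continuous function $\cV_s$ tends to zero at both ends of $\R_+$. Multiplication by
$\cV_s$ is thus compact from $\cH$ to $L^2$. The left-hand side of \eqref{eq:weak}
is therefore represented by an operator $1+K(s)$ in $\cH$, where $K(s)$ is compact,
depends holomorphically on $s$ for $\Re s>0$, and tends to zero as $|s|\to\infty$.
By the analytic Fredholm theorem, $1+K(s)$ is invertible in $\{\Re s\ge a\}$ except
at finitely many points, where it has a nontrivial kernel. Together with
Lemma~\ref{lem:scalar}, this proves the first assertion.

\subsection{Large Fourier modes}

By \eqref{eq:equiv} and the Fredholm alternative, the second assertion follows if
we show that any solution of \eqref{eq:weak} satisfies
$\|v\|_\cH\le C\|\cF\|_{\cH^*}$, uniformly for large $m$ and $\Re s\ge a$. We adapt
the rescaling argument of \cite[Section~4.3]{GS2}. If the estimate fails, there
are sequences $m_n\to\infty$ and $s_n$ with $\Re s_n\ge a$, and solutions $v_n$
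such that $\|v_n\|_\cH=1$ and $\|\cF_n\|_{\cH^*}\to0$, the norms being those
associated with $m_n$. Let $\gamma_n=s_n+im_n\Lambda$. Taking $\varphi=v_n$ in
\eqref{eq:weak}, we find
\[
  1 \,\le\, \int_0^\infty\frac{|\cB_2|}{|\gamma_n|^2}\,|v_n|^2\,r\dd r+o(1)
  \,\le\, \frac12+\frac{\|\cB_2\|_{L^\infty}}{a^2}\int_{S_n}|v_n|^2\,r\dd r+o(1)\,,
\]
where $S_n=\{r>0\,|\,2|\cB_2(r)|\ge|\gamma_n(r)|^2\}$. Hence
\begin{equation}\label{eq:mass}
  \liminf_{n\to\infty}\int_{S_n}|v_n|^2\,r\dd r \,>\, 0\,.
\end{equation}
On $S_n$ we have $2|\cB_2|\ge a^2$, so that these sets lie in a fixed compact
interval of $\R_+$. Moreover $\gamma_n$ is uniformly bounded on $S_n$, and
\eqref{eq:mono} then implies that the diameter of $S_n$ is $\cO(1/m_n)$. We choose
$r_n\in S_n$. Along a subsequence, $r_n\to r_*>0$ and $\gamma_n(r_n)\to\gamma_*$,
with $\Re\gamma_*\ge a$.

The rescaled functions $w_n(y)=m_n^{-1/2}v_n(r_n+y/m_n)$ are uniformly bounded in
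$H^1$ on the intervals $|y|\le m_nr_*/2$. A subsequence converges, weakly in
$H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to a limit $w\in H^1(\R)$, which is
nonzero by \eqref{eq:mass}. For $\chi\in C_c^\infty(\R)$, the test functions
$m_n^{1/2}\chi(m_n(r-r_n))$ are bounded in $\cH$. Using them in \eqref{eq:weak} and
passing to the limit, we obtain
\[
  -\frac{r_*^2}{1+\beta^2r_*^2}\,w''
  +\Bigl(1+\frac{\cB_2(r_*)}{(\gamma_*+i\Lambda'(r_*)y)^2}\Bigr)w \,=\, 0\,,
  \qquad y\in\R\,.
\]
The variable $\zeta=(\beta^2+r_*^{-2})^{1/2}\bigl(y-i\gamma_*/\Lambda'(r_*)\bigr)$
runs over a horizontal line in the upper half-plane, and the equation becomes
$\partial_\zeta^2w=(1-J/\zeta^2)w$ for some $J\in\R$. Its solutions that are square
integrable as $y\to+\infty$ are the multiples of $\zeta^{1/2}K_\alpha(\zeta)$, where
$\alpha^2=1/4-J$. Whatever the sign of $J$, this function is equivalent to
$(\pi/2)^{1/2}e^{-\zeta}$ as $|\zeta|\to\infty$ with $0\le\arg\zeta\le\pi$, see
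\cite[(9.7.2)]{AS}, and it is thus unbounded as $y\to-\infty$. Therefore $w=0$, a
contradiction. This concludes the proof of Proposition~\ref{prop:res}. \QED

\section{Appendix: auxiliary results}\label{sec6}

\subsection{A normal form for two merging singular points}\label{sec61}

We recall the Liouville transformation \cite[Chapter~6]{Ol}: if
$\tilde w''=\tilde Q\tilde w$, then $w=(Y')^{-1/2}\tilde w(Y)$ satisfies
\[
  w'' \,=\, \Bigl(\tilde Q(Y)\,Y'^2-\frac12\{Y,x\}\Bigr)w\,,\qquad
  \{Y,x\} \,=\, \frac{Y'''}{Y'}-\frac32\Bigl(\frac{Y''}{Y'}\Bigr)^2\,.
\]
We use it to replace the function $g$ in \eqref{eq:Qg} by a constant. Let $\cW_l$
be the Banach space of power series $v=\sum_{n\ge0}v_nx^n$ with norm
$\sum(1+n)^l|v_n|$. An element of $\cW_l$ is called real if its coefficients are
real.

\begin{lem}\label{lem:normal}
Let $m\ge2$. There is a holomorphic map
$(g,x_0,\kappa)\mapsto(v,\eta)\in\cW_3\times\C$, defined near $(2,0,0)$ in
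$\cW_0\times\C^2$ and sending that point to $(0,2)$, such that the function
$Y(x)=x+x(x-x_0)v(x)$ satisfies
\begin{equation}\label{eq:conj}
  Q_\eta(Y)\,Y'^2-\frac12\{Y,x\} \,=\, Q_g(x)\,,\qquad |x|<1\,.
\end{equation}
Real data are mapped to real pairs $(v,\eta)$, and $\eta=g(0)$ if $x_0=\kappa=0$.
\end{lem}

\begin{proof}
The space $\cW_0$ is a Banach algebra. For $|b|<1$, the divided difference
$\Delta_bf=(f(x)-f(b))/(x-b)$ defines an operator in $\cW_0$ of norm at most
$(1-|b|)^{-1}$, which depends holomorphically on $b$. Let
\[
  p_0 \,=\, \frac Yx \,=\, 1+(x-x_0)v\,,\qquad
  p_1 \,=\, \frac{Y-x_0}{x-x_0} \,=\, 1+xv\,.
\]
The function $Y'^2/p_0^2$ equals $1$ at $x=0$, and $Y'^2/(p_0p_1^2)$ equals $1$ at
$x=x_0$. After multiplication by $x(x-x_0)$, equation \eqref{eq:conj} thus becomes
$\cT(v,\eta,x_0,\kappa)=g$, where
\[
  \cT \,=\, \frac{m^2-1}{4}\,(x-x_0)\,\Delta_0\Bigl(\frac{Y'^2}{p_0^2}\Bigr)
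  +\kappa\,\Delta_{x_0}\Bigl(\frac{Y'^2}{p_0p_1^2}\Bigr)
  +\frac{\eta\,Y'^2}{p_0p_1}-\frac{x(x-x_0)}{2}\,\{Y,x\}\,.
\]
This is a holomorphic map from a neighborhood of $(0,2,0,0)$ in $\cW_3\times\C^3$
into $\cW_0$. When $x_0=\kappa=0$ it reduces to
\[
  \cT \,=\, \Bigl(\frac{m^2-1}{4}+\eta\Bigr)\Bigl(\frac{xY'}{Y}\Bigr)^2
  -\frac{m^2-1}{4}-\frac{x^2}{2}\,\{Y,x\}\,,\qquad Y \,=\, x+x^2v\,.
\]
This expression equals $\eta$ if $x=0$ or if $v=0$. Its differential with respect
to $(v,\eta)$ at the point $(0,2)$ is
\[
  \Bigl(\sum_{n\ge1}a_nx^{n-1},\,a_0\Bigr) \,\longmapsto\,
  a_0+\sum_{n\ge1}\frac n2\,(\mu^2-n^2)\,a_nx^n\,.
\]
Since $\mu\notin\Z$, this is an isomorphism from $\cW_3\times\C$ onto $\cW_0$. The
implicit function theorem gives the desired map, and the reality property follows
from local uniqueness.
\end{proof}

\subsection{Estimates in Sobolev spaces}\label{sec62}

\begin{lem}\label{lem:sobolev}
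Assume that $\|e^{tL}\|_{X_\beta\to X_\beta}\le Ce^{at}$ for some $a>0$ and all
$t\ge0$. Then the same bound holds in $X_\beta\cap H^l$ for every integer $l\ge0$,
with a constant depending on $l$. Moreover, any eigenfunction of $L$ in a Fourier
sector of $X_\beta$, whose eigenvalue has positive real part, belongs to $H^l$ for
all $l$.
\end{lem}

\begin{proof}
Let $u=e^{tL}u_0$, $\omega=\curl u$, and $\bar\omega=\curl\bar u=We_z-U'e_\theta$.
Then
\[
  \partial_t\omega+(\bar u\cdot\nabla)\omega-(\omega\cdot\nabla)\bar u \,=\, Bu\,,
  \qquad Bu \,:=\, (\bar\omega\cdot\nabla)u-(u\cdot\nabla)\bar\omega\,.
\]
The homogeneous equation is solved by the push-forward $S(t)$ under the flow
$(r,\theta,z)\mapsto(r,\theta+t\Omega(r),z+tU(r))$. That flow preserves volume, and
its Cartesian derivatives of any positive order are bounded by polynomials in
$|t|$. Hence $S(t)$ grows at most polynomially in $H^l$ for all $l\ge0$, and also in
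$H^{-1}$ by duality. We have
\begin{equation}\label{eq:duhamel}
  \omega(t) \,=\, S(t)\omega(0)+\int_0^tS(t-\tau)Bu(\tau)\dd\tau\,.
\end{equation}
A helical field satisfies $r(e_\theta\cdot\nabla)u=e_z\times u-\beta^{-1}\partial_zu$.
As $U'/r=2\cU'(r^2)$ is smooth and rapidly decreasing, it follows that
\begin{equation}\label{eq:Bu}
  \|Bu\|_{H^l} \,\le\, C_l\bigl(\|u\|_{H^l}+\|\partial_zu\|_{H^l}\bigr)\,.
\end{equation}

Suppose that the semigroup bound holds in $H^l$, and let
$u_0\in X_\beta\cap H^{l+1}$. Since $\partial_z$ commutes with $e^{tL}$, estimate
\eqref{eq:Bu} gives $\|Bu(t)\|_{H^l}\le Ce^{at}\|u_0\|_{H^{l+1}}$. By
\eqref{eq:duhamel} the same bound holds for $\|\omega(t)\|_{H^l}$, because $a>0$. As
$\|u\|_{H^{l+1}}\le C(\|u\|_{L^2}+\|\omega\|_{H^l})$, the first claim follows by
induction.

Finally, let $\Psi$ be an eigenfunction as in the statement, with eigenvalue $s$.
We apply \eqref{eq:duhamel} to $u=e^{st}\Psi$, divide by $e^{st}$, and let
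$t\to+\infty$ in $H^{-1}$. This gives
\[
  \curl\Psi \,=\, \int_0^\infty e^{-s\tau}S(\tau)B\Psi\dd\tau\,.
\]
Since $\partial_z\Psi=ik\Psi$, this identity and \eqref{eq:Bu} show that
$\Psi\in H^l$ implies $\Psi\in H^{l+1}$.
\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AS} M. Abramowitz and I. Stegun, {\em Handbook of Mathematical
Functions}, National Bureau of Standards, 1964.

\bibitem{AO} D. Albritton and W. S. O\.za\'nski, Linear and nonlinear instability
of vortex columns, arXiv:2310.20674.

\bibitem{BG} A. P. Bassom and A. D. Gilbert, The spiral wind-up of vorticity in an
inviscid planar vortex, J. Fluid Mech. {\bf 371} (1998), 109--140.

\bibitem{Ba} G. K. Batchelor, Axial flow in trailing line vortices, J. Fluid Mech.
{\bf 20} (1964), 645--658.

\bibitem{EN} K.-J. Engel and R. Nagel, {\em One-Parameter Semigroups for Linear
Evolution Equations}, Springer, 2000.

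\bibitem{FJ} D. Fabre and L. Jacquin, Viscous instabilities in trailing vortices
at large swirl numbers, J. Fluid Mech. {\bf 500} (2004), 239--262.

\bibitem{FL} D. Fabre and S. Le Diz\`es, Viscous and inviscid centre modes in the
linear stability of vortices: the vicinity of the neutral curves, J. Fluid Mech.
{\bf 603} (2008), 1--38.

\bibitem{GS1} Th. Gallay and D. Smets, Spectral stability of inviscid columnar
vortices, Anal. PDE {\bf 13} (2020), 1777--1832.

\bibitem{GS2} Th. Gallay and D. Smets, On the linear stability of vortex columns
in the energy space, J. Math. Fluid Mech. {\bf 21} (2019); arXiv:1811.07584.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl
equations, Comm. Pure Appl. Math. {\bf 53} (2000), 1067--1091.

\bibitem{He} C. J. Heaton, Centre modes in inviscid swirling flows and their
application to the stability of the Batchelor vortex, J. Fluid Mech. {\bf 576}
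(2007), 325--348.

\bibitem{HG} L. N. Howard and A. S. Gupta, On the hydrodynamic and hydromagnetic
stability of swirling flows, J. Fluid Mech. {\bf 14} (1962), 463--476.

\bibitem{LF} S. Le Diz\`es and D. Fabre, Large-Reynolds-number asymptotic analysis
of viscous centre modes in vortices, J. Fluid Mech. {\bf 585} (2007), 153--180.

\bibitem{LBP} S. Leibovich, S. N. Brown, and Y. Patel, Bending waves on inviscid
columnar vortices, J. Fluid Mech. {\bf 173} (1986), 595--624.

\bibitem{LS} S. Leibovich and K. Stewartson, A sufficient condition for the
instability of columnar vortices, J. Fluid Mech. {\bf 126} (1983), 335--356.

\bibitem{LSP} M. Lessen, P. J. Singh, and F. Paillet, The stability of a trailing
line vortex. Part 1. Inviscid theory, J. Fluid Mech. {\bf 63} (1974), 753--763.

\bibitem{MP} E. W. Mayer and K. G. Powell, Viscous and inviscid instabilities of a
trailing vortex, J. Fluid Mech. {\bf 245} (1992), 91--114.

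\bibitem{Ol} F. W. J. Olver, {\em Asymptotics and Special Functions}, Academic
Press, 1974.

\bibitem{PK} V. L. Pokrovskii and I. M. Khalatnikov, On the problem of
above-barrier reflection of high-energy particles, Soviet Phys. JETP {\bf 13}
(1961), 1207--1210.

\bibitem{SB} K. Stewartson and S. N. Brown, Near-neutral centre-modes as inviscid
perturbations to a trailing line vortex, J. Fluid Mech. {\bf 156} (1985),
387--399.

\bibitem{SC} K. Stewartson and K. Capell, On the stability of ring modes in a
trailing line vortex: the upper neutral points, J. Fluid Mech. {\bf 156} (1985),
369--386.

\end{thebibliography}

\end{document}
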